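# A product formula for the size of weight and tensor product multiplicities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Weyl's formula gives the dimension of an irreducible representation $V_\lambda$ of a complex simple Lie algebra $\mathfrak g$ as a product over the positive roots. We show that each individual weight multiplicity $m_\lambda(\mu)$ is also such a product, up to a factor bounded in terms of $\mathfrak g$ alone. We then prove a formula of the same kind for every nonzero tensor product or branching multiplicity.

Exact positive formulas for $m_\lambda(\mu)$ are known, such as those of Littelmann [Li] and Sahi [S]; see also [McS] for a continuous counterpart of the positivity in [S]. They involve unboundedly many terms and do not display the size of the answer. The asymptotic formula of Heckman [He] and Guillemin–Sternberg [GS] does give the size, but only well inside the cone of admissible weights. Our formulas hold uniformly up to the boundary, however many different scales the weights involve.

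For $\mathfrak{sl}_3$, in the notation below, our product is $1+\min(l_1,l_2,b_1,b_2)$, which is the exact multiplicity.

Let $R\supset R^+$ be the roots and positive roots of $\mathfrak g$, with simple roots $\alpha_1,\dots,\alpha_n$, fundamental weights $\omega_i$, fundamental coweights $\omega_i^\vee$ and Weyl group $W$. Let $h=|R|/n$ be the Coxeter number. For $\alpha\in R^+$, let $S(\alpha)$ be the set of $i$ such that $\alpha_i$ occurs in $\alpha$. Since multiplicities are $W$-invariant, it suffices to consider a dominant weight $\mu$ of $V_\lambda$. Write
$$\lambda=\sum l_i\omega_i,\qquad \lambda-\mu=\sum b_i\alpha_i .$$

**Definition:** For $\alpha\in R^+$ and $1\le i\le n$ put

(1) $r_\alpha:=\min\big(\max_{j\in S(\alpha)}l_j,\ \min_{j\in S(\alpha)}b_j\big)$,

(2) $s_i:=\max\{r_\alpha\mid i\in S(\alpha)\}$,

(3) $M_\lambda(\mu):=\prod_{\alpha\in R^+}(1+r_\alpha)\Big/\prod_{i=1}^n(1+s_i)$.

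**1.1. Theorem.** *For every dominant $\lambda$ and every dominant weight $\mu$ of $V_\lambda$,*
$$|R|^{-|R|}\,M_\lambda(\mu)\ \le\ m_\lambda(\mu)\ \le\ h^{|R^+|-n}\,M_\lambda(\mu).$$

We write $f\asymp g$ if $C^{-1}g\le f\le Cg$ with $C$ independent of the weights. If $\mu=0$, then every $b_i\asymp|\lambda|$. The theorem therefore gives
$$m_\lambda(0)\asymp \dim V_\lambda\big/(1+|\lambda|)^n$$
for all dominant $\lambda$ in the root lattice.

On a single ray, the theorem says that $m_{N\lambda}(N\mu)$ grows with exponent $\#\{\alpha\mid r_\alpha>0\}-\#\{i\mid s_i>0\}$. This exponent was determined in [GG] and [BJK], and the case of multiplicity one in [BZ]. These are the closest earlier results that we know.

To state the general theorem, we call $A=\bigoplus_{\theta\in\mathbb Z^m}A_\theta$ a *multiplicity algebra* if it is a finitely generated graded integral domain over $\mathbb C$, with $A_0=\mathbb C$, whose degrees generate a cone $\Gamma$ containing no line.

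For example, let $H$ be a connected reductive subgroup of a semisimple group $G$, with maximal unipotent subgroups $U_H$ and $U$. Then $\mathbb C[G/U]^{U_H}$ is a multiplicity algebra; see [Gr] for finite generation. Its graded dimensions are the branching multiplicities from $G$ to $H$, which include weight and tensor product multiplicities. Kronecker coefficients with a bounded number of rows are also the graded dimensions of a multiplicity algebra.

**Definition:** If $A_\theta\ne0$, let $\deg\theta$ be the exponent of growth of $N\mapsto\dim A_{N\theta}$. For $j\ge1$, let $\Gamma_j$ be the closure of the union of the rays $\mathbb R_{\geq 0}\theta$ with $\deg\theta<j$.

**1.2. Theorem.** *Let $A$ be a multiplicity algebra. Each $\Gamma_j$ is a union of faces of $\Gamma$, and $\deg$ has a largest value $d$. Uniformly over all $\theta$ with $A_\theta\neq0$,*
$$\dim A_\theta\ \asymp\ \prod_{j=1}^d\big(1+\operatorname{dist}(\theta,\Gamma_j)\big).$$

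Thus finitely many integers, one for each face of $\Gamma$, determine the size of every nonzero multiplicity. This goes beyond the known descriptions of growth along rays [KK] and of stability along rays of degree zero [SS].

Let $v(\theta)=\limsup_N N^{-d}\dim A_{N\theta}$ be the semiclassical multiplicity, or volume.

**1.3. Corollary.** *Fix a lattice point $\eta$ in the relative interior of $\Gamma$. Uniformly over all $\theta$ with $A_\theta\ne0$:*

(1) $\dim A_\theta\asymp v(\theta+\eta)$;

(2) $\dim A_{\theta+\xi}\,\dim A_{\theta-\xi}\le C(\dim A_\theta)^2$ *for all $\xi\in\mathbb Z^m$.*

For $\theta=(\lambda_1,\lambda_2,\lambda_3)$, put $c(\theta)=\dim(V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3})^{\mathfrak g}$. Here one may take $\eta=(\rho,\rho,\rho)$, where $\rho=\sum\omega_i$ (Lemma 6.2). So *every nonzero tensor product multiplicity is comparable to the volume at the $\rho$-shifted weights.*

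Okounkov [O2] conjectured that Littlewood–Richardson coefficients are log-concave, and this was disproved in [CDW]. Part (2) and the saturation theorem [KT] show that the conjecture is true up to a constant depending only on the rank.

For regular triples the product can be made explicit. Let $G$ be the simply connected group with Lie algebra $\mathfrak g$, with Borel subgroup $B$ and standard maximal parabolic subgroups $P_i$. Call $(w_1,w_2,w_3)\in W^3$ *$i$-admissible* if general translates of the three cells $Bw_aP_i/P_i$ meet. Equivalently, the product of their Schubert classes is nonzero. Put
$$h_i(\theta):=\min_{i\text{-admissible}}\Big(-\sum_{a=1}^3(\lambda_a,w_a\omega_i^\vee)\Big).$$
This is the least slack in the generalized Horn inequalities [BS] attached to $P_i$. Call $\theta$ *$\varepsilon$-regular* if each $(\lambda_a,\alpha_i^\vee)$ is at least $\varepsilon$ times the sum of all these numbers.

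**1.4. Theorem.** *Fix $\varepsilon>0$. Uniformly over all $\varepsilon$-regular $\theta$ with $c(\theta)\ne0$,*
$$c(\theta)\ \asymp\prod_{\alpha\in R^+\ \mathrm{not\ simple}}\Big(1+\min_{i\in S(\alpha)}h_i(\theta)\Big).$$

The proofs use three known tools. The first is to bound multiplicities from below by multiplying elements of a domain, as in [O1], [KK] and the method of essential monomials of Vinberg and [FFL]. The second is the rounding argument of [CGST] from integer programming. The third is Luna's slice theorem [Lu].

Our results stop short of the main open problems in this area. They do not decide which multiplicities vanish, so they do not settle the saturation conjecture of [KM]. We have not extended them to Heckman–Opdam polynomials, and they do not address Stanley's positivity conjecture [St]. The constants are explicit only in Theorem 1.1.

## 2. Preliminaries

We call a function on a polyhedral cone *piecewise linear* if the cone is a finite union of polyhedral cones on each of which the function is linear.

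**2.1. Lemma.** *Let $f,g\ge0$ be piecewise linear on a polyhedral cone. If $f$ vanishes wherever $g$ does, then $f\le Cg$ for some constant $C$.*

*Proof:* Cover the cone by finitely many polyhedral cones on which both functions are linear. It suffices to choose $C$ so that the inequality holds at their finitely many generators. ∎

The next lemma and its proof are from [CGST].

**2.2. Lemma.** *Let $g_1,\dots,g_p\in\mathbb Z^m$. There is a constant $C_0$ with the following property. Suppose that*
$$\theta=\sum k_a^0g_a=\sum y_ag_a,\qquad k^0\in\mathbb Z_{\ge0}^p,\quad y\in\mathbb R_{\ge0}^p.$$
*Then $\theta=\sum k_ag_a$ for some $k\in\mathbb Z^p_{\ge0}$ with $|k_a-y_a|\le C_0$ for all $a$.*

*Proof:* The space of linear relations among the $g_a$ meets each closed orthant of $\mathbb R^p$ in a rational polyhedral cone. Fix integral generators for each of these cones.

Write $y-k^0=\sum t_lz_l$ with $t_l\ge0$, where the $z_l$ are the generators for an orthant containing $y-k^0$. Put $k=k^0+\sum\lfloor t_l\rfloor z_l$. Each $k_a$ lies between $k_a^0$ and $y_a$, so it is nonnegative. Moreover $|k-y|\le\sum|z_l|$. ∎

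We also use two standard facts about root systems.

First, let $\mathcal C$ be the convex cone of real pairs $(x,y)$ such that $x$ is dominant and
$$\phi_{w,i}(x,y):=(x,\omega_i^\vee)-(y,w\omega_i^\vee)\ge0\qquad(w\in W,\ 1\le i\le n).$$
For integral weights, $\mu$ is a weight of $V_\lambda$ exactly when $(\lambda,\mu)\in\mathcal C$ and $\lambda-\mu$ lies in the root lattice.

Second, the entries $(\omega_j,\omega_i^\vee)$ of the inverse Cartan matrix are positive and at most $h$. This can be read from the tables in [Bo].

## 3. The weight polytope

In this section and the next, $\lambda$ and $\mu$ are as in Theorem 1.1. For each $\alpha\in R^+$, fix $j(\alpha)\in S(\alpha)$ with $l_{j(\alpha)}\ge r_\alpha$.

**3.1. Lemma.** *There is a set $\mathcal B$ of $n$ linearly independent positive roots such that*
$$M_\lambda(\mu)=\prod_{\alpha\in R^+\setminus\mathcal B}(1+r_\alpha).$$

*Proof:* We claim that, for each $t\ge0$, the roots with $r_\alpha\ge t$ span the same space as the simple roots $\alpha_i$ with $s_i\ge t$.

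One inclusion is clear. For the other, let $r_\alpha\ge t$ and $i\in S(\alpha)$. The sum of the simple roots along the path from $j(\alpha)$ to $i$ in the Dynkin diagram is a root $\gamma$. Since $S(\alpha)$ is connected, $j(\alpha)\in S(\gamma)\subset S(\alpha)$, and so $r_\gamma\ge t$. These roots $\gamma$ span all the $\alpha_i$ with $i\in S(\alpha)$.

Now choose $\mathcal B$ greedily, in decreasing order of $r_\alpha$. By the claim, the numbers $r_\alpha$ for $\alpha\in\mathcal B$ are a rearrangement of the $s_i$. ∎

The next lemma measures how much room there is around $(\lambda,\mu)$ in $\mathcal C$.

**3.2. Lemma.** *Let $\alpha\in R^+$ and $j=j(\alpha)$. If $0\le p\le t\le r_\alpha/(2|R|)$, then*
$$(\lambda,\mu)-(t\omega_j,\ t\omega_j-p\alpha)\in\mathcal C.$$

*Proof:* The first component is dominant because $t\le l_j$. Fix $\phi=\phi_{w,i}$. We must show that
$$\phi(t\omega_j,t\omega_j-p\alpha)\le\phi(\lambda,\mu).$$

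Write $w\omega_i^\vee=\omega_i^\vee-\gamma$, where $\gamma=\sum_{a\in K}c_a\alpha_a^\vee$ with integers $c_a\ge1$. The set $K$ is empty, or is connected and contains $i$. Indeed, $w\omega_i^\vee$ is reached from $\omega_i^\vee$ by simple reflections, each of which subtracts a positive multiple of a simple coroot. At each step, the node used must be $i$, or belong to the current support, or be adjacent to it.

With $u_a=(\mu,\alpha_a^\vee)\ge0$, we have
$$\phi(\lambda,\mu)=b_i+(\mu,\gamma)\ge b_i+\sum_{a\in K}u_a,\tag{1}$$
$$\phi(t\omega_j,t\omega_j-p\alpha)=t(\omega_j,\gamma)+p(\alpha,\omega_i^\vee-\gamma).\tag{2}$$

The quantity (2) vanishes unless $S(\alpha)$ contains $i$, a node of $K$, or a node adjacent to $K$. We may therefore assume that there is a path $i=i_0,\dots,i_q$ of distinct nodes with $i_0,\dots,i_{q-1}\in K$ and $i_q\in S(\alpha)$.

Put $b_{i_{-1}}=0$. For $0\le a<q$,
$$u_{i_a}=l_{i_a}-\Big(\sum_e b_e\alpha_e,\ \alpha_{i_a}^\vee\Big)\ \ge\ b_{i_{a-1}}-2b_{i_a}+b_{i_{a+1}}.$$
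Summing these inequalities and using (1) shows that each increment $b_{i_a}-b_{i_{a-1}}$, for $0\le a\le q$, is at most $\phi(\lambda,\mu)$. Hence
$$r_\alpha\le b_{i_q}\le n\,\phi(\lambda,\mu).$$

On the other hand, $\omega_j-\alpha$ is a weight of $V_{\omega_j}$. So $t\omega_j-p\alpha$ lies in the convex hull of $W(t\omega_j)$. If $w_0$ is the longest element of $W$, it follows that (2) is at most
$$t(\omega_j-w_0\omega_j,\ \omega_i^\vee)\le2ht\le r_\alpha/n\le\phi(\lambda,\mu).$$
This proves the lemma. ∎

## 4. Weight multiplicities

Let $v_\lambda$ be a highest weight vector of $V_\lambda$, and let $f_\alpha$, for $\alpha\in R^+$, be root vectors spanning $\mathfrak n^-$.

*Proof:* (of Theorem 1.1, upper bound) The graded space of $V_\lambda$ for the Poincaré–Birkhoff–Witt filtration is a cyclic module over the commutative algebra $S(\mathfrak n^-)$. Its generator is killed by each $f_\alpha^{(\lambda,\alpha^\vee)+1}$. So $m_\lambda(\mu)$ is at most the number of integer families $(p_\alpha)$ with
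$$0\le p_\alpha\le(\lambda,\alpha^\vee),\qquad\sum p_\alpha\alpha=\lambda-\mu .$$

Coroots have height less than $h$, so the first condition gives $p_\alpha\le h\max_{j\in S(\alpha)}l_j$. The second gives $p_\alpha\le b_j$ for all $j\in S(\alpha)$. Thus $p_\alpha\le hr_\alpha$.

Let $\mathcal B$ be as in Lemma 3.1. The $p_\alpha$ with $\alpha\notin\mathcal B$ determine the others, so
$$m_\lambda(\mu)\le\prod_{\alpha\notin\mathcal B}(1+hr_\alpha)\le h^{|R^+|-n}M_\lambda(\mu).$$
This is the upper bound. ∎

*Proof:* (of Theorem 1.1, lower bound) For a dominant weight $\kappa$ and a weight $\nu$, let $A_\kappa(\nu)$ be the space of polynomials
$$z\longmapsto\xi\Big(\exp\big(\textstyle\sum z_\alpha f_\alpha\big)v_\kappa\Big),$$
where $\xi\in V_\kappa^*$ vanishes on all weight spaces except that of weight $\nu$. Its dimension is $m_\kappa(\nu)$, since $v_\kappa$ generates $V_\kappa$ under $\mathfrak n^-$. The embedding $V_{\kappa+\kappa'}\subset V_\kappa\otimes V_{\kappa'}$ gives
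$$A_\kappa(\nu)\,A_{\kappa'}(\nu')\subset A_{\kappa+\kappa'}(\nu+\nu').\tag{3}$$

For $j=j(\alpha)$ we have $f_\alpha v_{\omega_j}\neq0$. Hence $A_{\omega_j}(\omega_j-\alpha)$ contains a polynomial
$$y_\alpha=z_\alpha+\text{terms of higher degree}.$$
The $y_\alpha$ are algebraically independent. Also $1\in A_{\omega_j}(\omega_j)$.

Put
$$t_\alpha=\lfloor r_\alpha/|R|^2\rfloor,\qquad\lambda'=\sum t_\alpha\omega_{j(\alpha)}.$$
By (3), for $0\le p_\alpha\le t_\alpha$ the monomial $\prod y_\alpha^{p_\alpha}$ lies in $A_{\lambda'}(\lambda'-\sum p_\alpha\alpha)$.

The coefficient of $\alpha_i$ in $\sum p_\alpha\alpha$ is at most $|R^+|\,h\,s_i/|R|^2\le s_i$. So at most $\prod(1+s_i)$ different weights occur. For one of them, say $\mu'=\lambda'-\sum p_\alpha\alpha$, we get
$$m_{\lambda'}(\mu')\ \ge\ \frac{\prod(1+t_\alpha)}{\prod(1+s_i)}\ \ge\ |R|^{-|R|}M_\lambda(\mu),$$
because $1+t_\alpha\ge(1+r_\alpha)/|R|^2$.

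The pair $(\lambda-\lambda',\mu-\mu')$ is the average, over $\alpha\in R^+$, of the points
$$(\lambda,\mu)-|R^+|\,\big(t_\alpha\omega_{j(\alpha)},\ t_\alpha\omega_{j(\alpha)}-p_\alpha\alpha\big).$$
Each of these lies in $\mathcal C$ by Lemma 3.2, so the pair does too. Its components are integral and differ by an element of the root lattice. Therefore $A_{\lambda-\lambda'}(\mu-\mu')\ne0$.

By (3), multiplication by a nonzero element of this space embeds $A_{\lambda'}(\mu')$ in $A_\lambda(\mu)$. This proves the lower bound. ∎

## 5. Multiplicity algebras

Let $x_1,\dots,x_p$ be nonzero homogeneous generators of $A$, with nonzero degrees $g_1,\dots,g_p$. In this section constants depend only on $A$ and on choices made once for all.

For $S\subset\{1,\dots,p\}$, consider the field generated by the Laurent monomials of degree zero in the $x_a$, $a\in S$. Let $d(S)$ be its transcendence degree over $\mathbb C$. For a face $F$ of $\Gamma$, put
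$$d(F)=d(\{a\mid g_a\in F\}),\qquad d=d(\Gamma).$$
The function $d(F)$ is increasing in $F$, and $d(\{0\})=0$.

For each face $F$, fix a linear form $\phi_F$ that is nonnegative on $\Gamma$ and vanishes there exactly on $F$. For $1\le j\le d$, define
$$\delta_j(\theta)=\min\{\phi_F(\theta)\mid d(F)<j\}.$$

**5.1. Proposition.** *For all lattice points $\theta\in\Gamma$,*
$$\dim A_\theta\le C\prod_{j=1}^d(1+\delta_j(\theta)).$$

*Proof:* Fix a monomial order. The monomials $x^k$ outside the initial ideal of the relations of $A$ form a basis of $A$; call them standard. Let $N_0$ exceed all exponents in a finite set of monomial generators of this initial ideal.

For a standard monomial $x^k$ of degree $\theta$, put $S=\{a\mid k_a\ge N_0\}$. No generator of the initial ideal is supported in $S$, since it would divide $x^k$. Hence the $x_a$ with $a\in S$ are algebraically independent.

List $S$ as $a_1,a_2,\dots$ with $k_{a_1}\ge k_{a_2}\ge\cdots$. There are boundedly many possibilities for this list and for the exponents outside $S$, so we may fix both.

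Call $a_i$ *free* if $g_{a_i}$ lies in the span of $g_{a_1},\dots,g_{a_{i-1}}$. The remaining degrees in the list are linearly independent. So $k$ is determined by $\theta$ and the free exponents.

Let $a_i$ be the $j$-th free index. The relations among $g_{a_1},\dots,g_{a_i}$ form a lattice of rank $j$. By algebraic independence, $d(\{a_1,\dots,a_i\})\ge j$. In particular $j\le d$.

If $d(F)<j$, it follows that $g_{a_l}\notin F$ for some $l\le i$. Then
$$\phi_F(\theta)\ge k_{a_l}\,\phi_F(g_{a_l})\ge C^{-1}k_{a_i}.$$
So the $j$-th free exponent is at most $C\delta_j(\theta)$, which proves the bound. ∎

**5.2. Proposition.** *If $A_\theta\ne0$, then*
$$\dim A_\theta\ge C^{-1}\prod_{j=1}^d(1+\delta_j(\theta)).$$

*Proof:* For $\theta\in\Gamma$ put
$$\sigma_a(\theta)=\max\{t\mid\theta-tg_a\in\Gamma\}=\min_{F\not\ni g_a}\frac{\phi_F(\theta)}{\phi_F(g_a)}.$$
This function is piecewise linear. It is positive exactly when $g_a$ lies in the smallest face containing $\theta$. Next put
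$$\tau_j(\theta)=\max_{d(S)\ge j}\ \min_{a\in S}\sigma_a(\theta).$$
If $\tau_j(\theta)=0$, the smallest face $F$ containing $\theta$ has $d(F)<j$, and so $\delta_j(\theta)=0$. By Lemma 2.1,
$$\delta_j\le C\tau_j\quad\text{on }\Gamma.\tag{4}$$

Now suppose $A_\theta\ne0$. For each $a$, we can write $\theta$ as a nonnegative real combination of $g_1,\dots,g_p$ in which $g_a$ has coefficient at least $\sigma_a(\theta)$. Average these $p$ expressions. Since $A_\theta\ne0$, there is also a nonnegative integral expression for $\theta$. Lemma 2.2 therefore gives a monomial $x^k$ of degree $\theta$ with
$$k_a\ge\sigma_a(\theta)/p-C_0\quad\text{for all }a.\tag{5}$$

Renumber the generators so that $\sigma_1(\theta)\ge\dots\ge\sigma_p(\theta)$. Let $a(j)$ be the least $a$ with $d(\{1,\dots,a\})\ge j$. Then $\tau_j(\theta)=\sigma_{a(j)}(\theta)$.

Choose successively algebraically independent elements $z_1,\dots,z_d$, with $z_j$ a Laurent monomial of degree zero in $x_1,\dots,x_{a(j)}$. We make this choice once for each ordering of the generators. All exponents in these monomials are then bounded in absolute value by a constant $E\ge1$.

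Put
$$T_j=\max\Big(0,\ \Big\lfloor\frac{\tau_j(\theta)/p-C_0}{Ed}\Big\rfloor\Big).$$
If $x_a$ occurs in $z_j$, then $a\le a(j)$, so (5) gives $T_j\le k_a/(Ed)$. Hence the elements
$$x^kz_1^{t_1}\cdots z_d^{t_d},\qquad0\le t_j\le T_j,$$
are monomials in the $x_a$ with nonnegative exponents. They lie in $A_\theta$. They are linearly independent because $A$ is a domain and the $z_j$ are algebraically independent.

Thus $\dim A_\theta\ge\prod(1+T_j)$. Since $1+T_j\asymp1+\tau_j(\theta)$, the result follows from (4). ∎

*Proof:* (of Theorem 1.2) Let $A_\theta\ne0$, and let $F$ be the smallest face containing $\theta$. Then $\delta_j(\theta)>0$ exactly when $j\le d(F)$. Applying the two propositions to $N\theta$ gives $\deg\theta=d(F)$.

The rays through such $\theta$ are dense in every face. Hence $d$ is the largest value of $\deg$, and $\Gamma_j$ is the union of the faces with $d(F)<j$.

It remains to show that $\phi_F\asymp\operatorname{dist}(\cdot,F)$ on $\Gamma$. One inequality holds because $\phi_F$ is linear and vanishes on $F$. For the other, write $\theta=\sum y_ag_a$ with $y_a\ge0$. Deleting the terms with $g_a\notin F$ gives a point of $F$ at distance at most $C\phi_F(\theta)$ from $\theta$. ∎

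*Proof:* (of Corollary 1.3) Every lattice point $\zeta\in\Gamma$ has a positive multiple that occurs as a degree. So the two propositions give $v(\zeta)\asymp\prod\delta_j(\zeta)$. Since $\phi_F(\eta)>0$ for every proper face $F$, we have $\delta_j(\theta+\eta)\asymp1+\delta_j(\theta)$. This proves (1).

Each $1+\delta_j$ is positive and concave on $\Gamma$, so their product is log-concave. This proves (2), whose left side vanishes unless $\theta\pm\xi\in\Gamma$. ∎

## 6. Tensor products

We now take $A=\mathbb C[(G/U)^3]^G$, so that $\dim A_\theta=c(\theta)$. The following proposition is close to the description of regular faces in [Re] and the reduction rule in [Ro]. We give a direct proof.

**6.1. Proposition.** *Let $\theta$ be a triple of regular dominant weights with $c(\theta)\ne0$. Then all $h_i(\theta)\ge0$. Moreover, $\deg\theta$ is the number of nonsimple positive roots $\alpha$ such that $h_i(\theta)>0$ for every $i\in S(\alpha)$.*

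*Proof:* Embed $X=(G/B)^3$ in $\mathbb P(V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3})$ by highest weight vectors. Let $\pi:X^{ss}\to Y$ be the quotient of the semistable locus. Then $\deg\theta=\dim Y$. We allow rational multiples of one-parameter subgroups.

We first interpret the $h_i$. Let $x=(g_aB)_a$ and $\tau=g\omega_i^\vee g^{-1}$, with $g_a^{-1}g\in Bw_aP_i$. The lowest $\tau$-weight occurring in a vector over $x$ is
$$\operatorname{wt}(x,\tau)=\sum_a(\lambda_a,w_a\omega_i^\vee).$$
There is a dense open $G$-stable set $X^0\subset X^{ss}$ on which the triples $(w_1,w_2,w_3)$ that arise, as $g$ varies, are exactly the $i$-admissible ones.

For semistable $x$, we have $\operatorname{wt}(x,\tau)\le0$, with equality exactly when $\lim_{t\to0}\tau(t)x$ is semistable. Hence $h_i(\theta)\ge0$, and for $x\in X^0$,
$$h_i(\theta)=0\iff\lim_{t\to0}\tau(t)x\in X^{ss}\ \text{ for some conjugate }\tau\text{ of }\omega_i^\vee.\tag{6}$$

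Take a general fibre of $\pi$, and a point $y$ in it with closed orbit. The stabilizer $G_y$ is reductive and lies in a Borel subgroup, so its identity component $Z$ is a torus. Let $L$ be the centralizer of $Z$. Each of the three Borel subgroups $B_a$ given by $y$ contains $Z$. Each therefore contains a maximal torus of $L$, and with it the centre of $L$. Thus $Z$ is the connected centre of $L$.

Let $\mathcal N=T_yX/T_y(Gy)$. As a virtual $Z$-module,
$$\mathcal N=\sum_{a=1}^3\mathfrak g/\mathfrak b_a\ -\ \mathfrak g/\mathfrak z.$$
Write $R_L^+$ for the positive roots of $L$, and $n_L$ for its semisimple rank. Counting weights gives
$$\dim\mathcal N_0=|R_L^+|-n_L,\qquad\dim\mathcal N_\chi+\dim\mathcal N_{-\chi}=\dim\mathfrak g_\chi\quad(\chi\ne0).\tag{7}$$

Put $\mathcal N'=\bigoplus_{\chi\ne0}\mathcal N_\chi$. At a general point of the quotient of a smooth variety, Luna's slice theorem [Lu] gives the following three facts:

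- $\mathcal N'$ has no nonconstant $Z$-invariant polynomial;
- $\dim Y=\dim\mathcal N_0$;
- the fibre of $\pi$ through $y$ is $G\times_{G_y}\mathcal N'$.

By the first fact, the weights of $\mathcal N'$ lie in an open half-space. By (7), they are then exactly the $Z$-weights of the nilradical of a parabolic subgroup $P$ with Levi factor $L$. After conjugation, we may assume that $P$ and $L$ are standard. Let $J$ index the simple roots of $L$. In view of (7), it remains to prove that $h_i(\theta)=0$ exactly when $i\notin J$.

The fibre is irreducible and meets $X^0$. So we may choose $x=[1,u]\in X^0$ in it such that every weight component of $u\in\mathcal N'$ is nonzero.

If $i\notin J$, then $\omega_i^\vee$ is a one-parameter subgroup of $Z$ that is nonnegative on all weights of $\mathcal N'$. Its limit at $x$ exists in the fibre, so $h_i(\theta)=0$ by (6).

Conversely, let $h_i(\theta)=0$, and take $\tau$ as in (6). The limit lies in the same fibre. Projecting to the affine variety $G/G_y$, we see that $\tau(t)G_y$ has a limit there.

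We use [BMRT, Theorem 3.3]: if the limit of a point of an affine $G$-variety under $\tau$ lies in the same $G$-orbit, then it lies in the same orbit of the unipotent radical of the parabolic subgroup $P(\tau)$. It follows that some conjugate $\tau'$ of $\tau$ under $P(\tau)$ lies in $G_y$, and hence in $Z$.

Conjugation by $P(\tau)$ does not change $\operatorname{wt}(x,\tau)$. So $\tau'(t)u$ converges, and $\tau'$ is nonnegative on every weight of $\mathcal N'$. Thus $\tau'$ is dominant and central in $L$. Being dominant and conjugate to $\omega_i^\vee$, it equals $\omega_i^\vee$. Therefore $i\notin J$. ∎

*Proof:* (of Theorem 1.4) We may assume that $\varepsilon$ is rational. The $\varepsilon$-regular points of $\Gamma$ then form a rational polyhedral cone, all of whose nonzero points are regular.

On this cone, let $e_j(\theta)$ be the $j$-th largest of the numbers $\min_{i\in S(\alpha)}h_i(\theta)$, with $\alpha$ positive and not simple. Extend the finite sequences $(e_j)$ and $(\delta_j)$ by zeros.

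By Proposition 6.1, the functions $e_j$ and $\delta_j$ are nonnegative and vanish at the same rational points. Both are piecewise linear, and their zero sets are finite unions of rational cones. So their zero sets agree, and Lemma 2.1 gives $e_j\asymp\delta_j$. Now apply Propositions 5.1 and 5.2. ∎

**6.2. Lemma.** *The triple $\eta=(\rho,\rho,\rho)$ lies in the relative interior of $\Gamma$.*

*Proof:* The duality $\lambda^*=-w_0\lambda$ preserves $\Gamma$. If $\kappa$ is dominant and self-dual, then $(\kappa,\kappa,0)$ and its permutations lie in $\Gamma$.

For $\theta\in\Gamma$ and large $N$, we can write
$$N\eta-\theta-\theta^*=(\kappa_2+\kappa_3,\ \kappa_1+\kappa_3,\ \kappa_1+\kappa_2)$$
with real, dominant, self-dual $\kappa_a$. This triple lies in $\Gamma$. Hence $\eta\in\Gamma$, and every face containing $\eta$ contains $\theta$. Since $\theta$ was arbitrary, the only such face is $\Gamma$. ∎
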